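\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dE}{\dot{\mathbb{E}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\BMO}{\mathrm{BMO}}

\title[The energy-critical KP-I equation]
{Global well-posedness and scattering for the energy-critical
Kadomtsev--Petviashvili I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quintic KP-I equation
$\pa_tu+\pa_x^3u-\pa_x^{-1}\pa_y^2u\pm\pa_x(u^5)=0$ on $\R^2$, whose
energy is scale invariant. In the defocusing case we prove global
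well-posedness and scattering for all data in the energy space. In the
focusing case we prove the same when $E[u_0]<E[W]$ and
$\|\pa_xu_0\|_{L^2}<\|\pa_xW\|_{L^2}$, where $W$ is a stationary solution
that optimizes an anisotropic Sobolev inequality. No symmetry or spatial
decay is assumed. If the second inequality is reversed, smooth solutions of
finite transverse variance blow up in finite time. The main tool is a virial
estimate in the transverse variable, with a weight built from the solution by
a convex envelope. It detects concentration at all small scales at once and
needs no compactness of the flow.
\end{abstract}

\maketitle

\section{Introduction}

We consider the quintic Kadomtsev--Petviashvili I (KP-I) equation
\begin{equation}\label{E:KP}
\pa_tu+\pa_x^3u-\pa_x^{-1}\pa_y^2u+\mu\,\pa_x(u^5)=0,\qquad u(0)=u_0,
\end{equation}
for a real function $u(t,x,y)$, $(x,y)\in\R^2$. It is focusing if $\mu=1$ and
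defocusing if $\mu=-1$. Writing $v=\pa_x^{-1}\pa_yu$, the conserved
quantities that we use are the mass $\int u^2$ and the energy
$$
E[u]=\frac12\int(u_x^2+v^2)-\frac\mu6\int u^6 .
$$
Let $\cD=\pa_xH^\infty(\R^2)$. The energy space $\E$ and its homogeneous
version $\dE$ are the completions of $\cD$ in the norms
$$
\|u\|_{\E}^2=\|u\|_2^2+\|u\|_{\dE}^2,\qquad
\|u\|_{\dE}^2=\|u_x\|_2^2+\|v\|_2^2 .
$$
The linear flow is denoted by $e^{tL}$, with $L=-\pa_x^3+\pa_x^{-1}\pa_y^2$.

Besides translations, the following maps take solutions to solutions.
\begin{itemize}
\item \emph{Scaling}: $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x,\lambda^2y)$.
\item \emph{Transverse Galilean shift}:
$u\mapsto u(t,x+\lambda y+\lambda^2t,y+2\lambda t)$.
\item \emph{Reflection}: $u\mapsto u(-t,-x,y)$.
\end{itemize}
Scaling leaves $E$ unchanged, so \eqref{E:KP} is energy-critical. A bound on
the energy does not by itself prevent concentration at a point.

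The focusing equation has a stationary solution $W\in\dE$,
\begin{equation}\label{E:W}
\pa_x^4W+\pa_x^2(W^5)=\pa_y^2W,
\end{equation}
which optimizes the inequality $\|u\|_6^6\lesssim\|u_x\|_2^4\|v\|_2^2$; see
\S\ref{S:ground}. We call $W$ a ground state. The numbers $E[W]$ and
$\|W_x\|_2$ depend only on the sharp constant. Since $W$ does not disperse,
one expects it to mark the limit of scattering, and our main result confirms
this.

\begin{theorem}\label{T:main}
Let $u_0\in\E$.
\begin{enumerate}
\item\label{I:global}
Suppose that $\mu=-1$, or that $\mu=1$ and
$$
E[u_0]<E[W],\qquad \|\pa_xu_0\|_2<\|W_x\|_2 .
$$
\begin{enumerate}
\item There is a global solution $u\in C(\R;\E)$ of \eqref{E:KP}, and
$$
\|u\|_{L^{15}_tL^{10}_{x,y}(\R\times\R^2)}\le C(E[u_0]).
$$
If $u_0\in\cD$, then $u$ is the classical solution and all its Sobolev norms
are bounded in time. The map $u_0\mapsto u$ is continuous from $\E$ to
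$L^\infty(\R;\E)$, and so is the unique continuous extension of the classical
flow.
\item The solution scatters: there are $\phi_\pm\in\E$ with
$\|u(t)-e^{tL}\phi_\pm\|_{\E}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\item\label{I:blowup}
Suppose that $\mu=1$, $E[u_0]<E[W]$ and $\|\pa_xu_0\|_2>\|W_x\|_2$. If
$u_0\in\cD$ and $yu_0\in L^2$, then the classical solution blows up in finite
time in both directions.
\end{enumerate}
\end{theorem}

The content of the theorem lies in part \eqref{I:global}. Part
\eqref{I:blowup} follows from a classical convexity argument and is included
to show that the threshold is the correct one. Both conditions are equalities
at $W$, and smooth data of both kinds accumulate at $W$ in $\dE$, as one sees
by approximating $(1\mp\delta)W$. For rough data, uniqueness is asserted only
among limits of smooth solutions.

The KP equations were introduced in \cite{KP} to describe long waves with weak
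transverse variation. For the quadratic KP-I equation, global well-posedness
is due to Molinet--Saut--Tzvetkov \cite{MST} for regular data and to
Ionescu--Kenig--Tataru \cite{IKT} in the energy space; see Guo--Molinet
\cite{GM} for recent progress. For a general power $u^p$, smooth local
solutions were constructed by Saut \cite{Saut} and I\'orio--Nunes \cite{IN}.
The cubic case was treated at lower regularity by Kenig--Ziesler \cite{KZ},
and the asymptotics of small, regular, localized solutions by
Hayashi--Naumkin--Saut \cite{HNS}. De Bouard--Saut \cite{dBS} showed that
solitary waves of positive speed cease to exist at $p=5$. Blow-up by the
transverse virial identity goes back to Turitsyn--Fal'kovich \cite{TF} and
Saut \cite{Saut}; see also Liu \cite{Liu} and the computations of Klein--Saut
\cite{KS}. To our knowledge, global regularity for large data at the critical
power $p=5$ was open for both signs.

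The model for Theorem \ref{T:main} is the energy-critical Schr\"odinger
equation. Scaling gives $\R^2$ homogeneous dimension three, so the closest
analogue is the quintic equation on $\R^3$. Its defocusing case is due to
Bourgain \cite{B} for radial data and to
Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} in general. The
focusing case is due to Kenig--Merle \cite{KM} for radial data, and the radial
assumption was removed recently by Su--Zhao \cite{SZ}. Equation \eqref{E:KP}
presents further difficulties. The usable virial identity involves only the
variable $y$, and its localization contains $\pa_x^{-1}u$, which the energy
does not control. Linear waves decay only like $|t|^{-1}$. Finally, the
nonlinearity loses a derivative, which local smoothing recovers with nothing
to spare.

The proof has three steps. The first, Proposition \ref{P:virial}, says that on
any time interval $I$ the potential energy at frequencies much larger than
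$|I|^{-1/3}$ is small on average. To prove it, we take the density
$\rho(y)=\int u^2\,dx$ and spread its peaks sideways until its height is at
most $\ep$. This is the one-dimensional case of partial balayage \cite{GS},
and the resulting function is the derivative of our virial weight. On each
plateau we obtain exactly the virial in the center-of-mass frame of that
plateau, which is coercive below $W$. Off the plateaus the computation is the
interaction identity of Planchon--Vega \cite{PV}. The errors become small after
averaging over $\ep$ and subtracting a paraproduct. The idea of letting the
density choose the scale of a Morawetz weight appears in \cite{SZ}, where a
radius $R(t)$ is selected at each time. Here every part of the solution
selects its own scale.

The second step bounds $\|u\|_{L^{15}L^{10}}$ using only the energy, the
dispersive estimate and Proposition \ref{P:virial}. We combine Bourgain's
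argument on nested time intervals, in the form given by Tao \cite{Tao}, with
Bessel's inequality for linear waves that have already dispersed. The third
step shows that this spacetime bound controls regularity. It uses smoothing
and maximal function estimates in the manner of Kenig--Ponce--Vega \cite{KPV}
and \cite{KZ}.

The paper is arranged as follows. Section \ref{S:local} collects the local
theory and the linear estimates, and \S\ref{S:ground} constructs $W$. In
\S\ref{S:dichotomy} we obtain the energy bounds and prove Theorem
\ref{T:main}\eqref{I:blowup}. The three steps above occupy
\S\ref{S:virial}--\ref{S:regularity}. In \S\ref{S:extension} we pass to the
energy space and finish the proof.

\section{Local theory and linear estimates}\label{S:local}

Let $\Lambda$ denote both the subadditive symbol $(\xi^4+\eta^2)^{1/4}$ and
its Fourier multiplier. Then
$$
\|\Lambda f\|_2\lesssim\|f\|_{\dE}=\|\Lambda^2\pa_x^{-1}f\|_2 .
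$$
The letters $K,M,N$ range over $2^{\mathbb Z}$. Let $P_{\le N}=\chi(\Lambda/N)$,
where $\chi$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes
on $[2,\infty)$. Put $P_{>N}=1-P_{\le N}$, $P_N=P_{\le N}-P_{\le N/2}$ and
$f_N=P_Nf$. Bernstein's inequality reads
$\|P_{\le N}f\|_r\lesssim N^{3/q-3/r}\|f\|_q$ for $q\le r$.

If $0<r<p$ and the numbers $g_N$ satisfy $|g_N|\le BN^{1/2}$, then
\begin{equation}\label{E:sum}
\Big(\sum_N|g_N|\Big)^p\lesssim B^{p-r}\sum_NN^{(p-r)/2}|g_N|^r .
\end{equation}
Indeed, if the last sum is $D^r$, then
$|g_N|\le\min(BN^{1/2},DN^{-(p-r)/2r})$, and we add two geometric series.
With $(p,r)=(6,2)$ this gives
\begin{equation}\label{E:refsob}
\|f\|_6\lesssim\|\Lambda f\|_2^{1/3}
\Big(\sup_NN^{-1/2}\|f_N\|_\infty\Big)^{2/3}\lesssim\|f\|_{\dE}.
\end{equation}

We use the dispersive estimate of Saut \cite{Saut},
\begin{equation}\label{E:disp}
\|e^{tL}f\|_r\lesssim|t|^{-(1-2/r)}\|f\|_{r'},\qquad2\le r\le\infty,
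\end{equation}
and the resulting Strichartz estimate
$\|e^{tL}f\|_{L^5_tL^{10/3}}\lesssim\|f\|_2$. By Bernstein's inequality the
latter implies $\|e^{tL}f\|_{L^5_tL^{10}}\lesssim\|f\|_{\E}$. Set
$$
\|u\|_{S(I)}=\|u\|_{L^{15}(I;L^{10}(\R^2))}.
$$
Apply \eqref{E:sum} with $(p,r)=(10,\frac{10}3)$, integrate in space, and take
the $L^{3/2}_t$ norm. This yields
\begin{equation}\label{E:refstr}
\|P_{>N}e^{tL}f\|_{S(I)}\lesssim\|\Lambda f\|_2^{1/3}
\Big(\sup_{M>N}M^{-1/2}\|e^{tL}f_M\|_{L^\infty(I\times\R^2)}\Big)^{2/3}.
\end{equation}

For $u_0\in\cD$ there is a unique maximal solution with $u$ and
$U=\pa_x^{-1}u$ continuous in time with values in $H^\infty$, and it continues
as long as $\|u\|_{H^3}$ stays bounded. This is the classical energy method
\cite{Saut,IN} together with Duhamel's formula for $U$. We call such solutions
\emph{smooth}. They conserve mass and energy.

Since $\|\pa_x(u^5)\|_{10/9}\le5\|u\|_{10}^4\|u_x\|_2$, estimate
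\eqref{E:disp} and the Hardy--Littlewood--Sobolev inequality give, for
$t_0\in I$ and $q\in\{5,15\}$,
\begin{equation}\label{E:duh}
\|u-e^{(t-t_0)L}u(t_0)\|_{L^q(I;L^{10})}
\lesssim\|u_x\|_{L^\infty L^2}\|u\|_{S(I)}^3\|u\|_{L^q(I;L^{10})}.
\end{equation}

We record two identities. For a smooth weight $\psi(x,y)$ that is bounded
together with its derivatives,
\begin{equation}\label{E:mass}
\frac d{dt}\int\psi u^2=\int\psi_x\big(v^2-3u_x^2+\tfrac{5\mu}3u^6\big)
+\int\psi_{xxx}u^2-2\int\psi_yuv .
\end{equation}
If $F,H$ are free waves in $H^\infty$ and $\varphi=\varphi(y)$ is bounded and
Lipschitz, then
\begin{equation}\label{E:mom}
\frac d{dt}\int\varphi F_xH_y=-\int\varphi'\big(2F_yH_y-\pa_y(FH_y)\big).
\end{equation}
To justify \eqref{E:mom}, and its version with forcing terms, first restrict
to frequencies $|\xi|\ge\nu$, which commutes with $\varphi$, and then let
$\nu\to0$.

\section{The ground state}\label{S:ground}

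\begin{lemma}\label{L:W}
There is a nonzero solution $W\in\dE$ of \eqref{E:W} such that, with
$a_0=\|W_x\|_2^2$, we have $E[W]=a_0/2$ and
\begin{equation}\label{E:sharp}
\|f\|_6^6\le\frac3{a_0^2}\,\|f_x\|_2^4\,\|\pa_x^{-1}f_y\|_2^2,\qquad f\in\dE,
\end{equation}
with equality for $f=W$.
\end{lemma}

\begin{proof}
Let $c$ be the supremum of $\|f\|_6^6$ over $\|f\|_{\dE}=1$. By
\eqref{E:refsob}, a maximizing sequence has a nonzero weak limit after scaling
and translation. Since $\|P_{>N}f\|_2\lesssim N^{-1}\|f\|_{\dE}$, we may assume
convergence almost everywhere. If the limit has squared norm $\theta$, the
Brezis--Lieb lemma gives $1\le\theta^3+(1-\theta)^3$. Hence $\theta=1$ and the
supremum is attained. A multiple $W$ of the maximizer satisfies
$\langle W,f\rangle_{\dE}=\int W^5f$ for all $f$, which implies \eqref{E:W}.

Apply $\|f\|_6^6\le c\|f\|_{\dE}^6$ to $f(x,\lambda y)$ and optimize in
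$\lambda$. This gives \eqref{E:sharp} with constant $27c/4$. For $W$ the best
choice must be $\lambda=1$, which means that equality holds and
$\|\pa_x^{-1}W_y\|_2^2=a_0/2$. Thus $\|W\|_6^6=\|W\|_{\dE}^2=3a_0/2$, and this
determines both the constant and $E[W]$.
\end{proof}

\section{Trapping versus blow-up}\label{S:dichotomy}

We use the sharp constant to separate two invariant regions and to give the
virial a sign in each, following Kenig--Merle \cite{KM} and Holmer--Roudenko
\cite[\S4]{HR}. That a virial in only some of the variables can detect the
ground state threshold is also the basis of Luo's work on waveguides
\cite{Luo}.

Let $\mu=1$ and $\cK[u]=\|v\|_2^2-\frac13\|u\|_6^6$. By \eqref{E:sharp},
\begin{equation}\label{E:K}
2E[u]=\|u_x\|_2^2+\cK[u],\qquad
\cK[u]\ge\big(1-a_0^{-2}\|u_x\|_2^4\big)\|v\|_2^2 .
\end{equation}
Suppose that $u$ is smooth and $2E[u]<a_0$. Then $\|u_x\|_2^2=a_0$ is
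impossible, so the sign of $\|u_x(t)\|_2^2-a_0$ does not change. If it is
negative, then $\cK\ge0$ and $\|u_x\|_2^2\le2E$, and \eqref{E:K} bounds
$\|v\|_2$ as well. Therefore, under the hypotheses of Theorem
\ref{T:main}\eqref{I:global}, there is $A=A(E[u_0])>1$ such that at all times
\begin{equation}\label{E:trap}
\|u(t)\|_{\dE}\le A,\qquad\text{and, if }\mu=1,\quad
\|u_x(t)\|_2^2\le(1-A^{-1})a_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{I:blowup}]
Now $\|u_x\|_2^2>a_0$, so $\cK[u(t)]\le2E-a_0<0$. For $\psi=\psi(y)$,
\eqref{E:mass} and \eqref{E:mom} give
$$
\frac{d^2}{dt^2}\int\psi u^2=4\int\psi''\big(v^2-\tfrac13u^6\big)-\int\psi''''U^2 .
$$
Take $\psi=R^2\psi_0(y/R)$, where $\psi_0$ equals $y^2$ near $0$, is constant
near infinity, and satisfies $|\psi_0'|^2\lesssim\psi_0$. Letting $R\to\infty$,
we see that $\int y^2u^2$ is finite and has second derivative $8\cK[u]$. A
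nonnegative function with second derivative below a negative constant cannot
exist on a half-line.
\end{proof}

In \S\ref{S:virial}--\ref{S:regularity} all solutions are smooth and satisfy
\eqref{E:trap}, time intervals are compact subsets of the lifespan, and
implicit constants may depend on $A$.

\section{A virial estimate adapted to the density}\label{S:virial}

\begin{proposition}[Concentration is rare]\label{P:virial}
For each $\delta>0$ there is $R=R(\delta,A)$ such that
$$
\int_I\|P_{>N}u(t)\|_6^6\,dt\le\delta|I|\qquad\text{whenever }N^3|I|\ge R .
$$
\end{proposition}

We work first at unit frequency. Set
$$
h=P_{>1}u,\quad\ell=P_{\le1}u,\quad H=\pa_x^{-1}h,\quad g=H_y,\quad
\kappa(t)=\|h\|_2+\|\ell\|_\infty\lesssim1,
$$
and
$$
\rho(t,y)=\int h^2\,dx,\qquad p(t,y)=\int hg\,dx,\qquad
m(t,y)=\int_{-\infty}^y\rho .
$$
Since $\rho_y=-2\int h_xg\,dx$, we have $\|\rho_y\|_{L^1}\lesssim1$.

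\subsection*{The truncation error}
We have $(\pa_t-L)H=-\mu(h^5+e)$, where $e=e_0+e_1$ and
$$
e_1=\sum_{j=1}^4\binom5jh^j\ell^{5-j},\qquad
e_0=P_{>1}(\ell^5)-P_{\le1}(h^5+e_1).
$$
H\"older's inequality gives $\|e_1\|_{6/5}\lesssim\kappa$,
$\|h^5\|_1\lesssim\kappa^{1/2}$ and $\|\nabla(\ell^5)\|_{6/5}\lesssim\kappa^2$.
So $e_0$, which has bounded frequency, is $O(\kappa^{1/2})$ in $L^{6/5}$, and
the same holds for its derivatives in every $L^r$ with $r\ge6/5$. For
$Y=Y(y)$ it follows that
\begin{equation}\label{E:e}
\|e\|_{6/5}+\Big\|\int he_x\,dx\Big\|_{L^1_y}\lesssim\kappa^{1/2},\qquad
\Big|\int eYh_y\Big|\lesssim\kappa^{1/2}\|Y\|_{W^{1,\infty}} .
\end{equation}
For $e_0$ the derivative is placed on $e_0$ or $Y$. For $e_1$ we write
$h^j\nabla h=\nabla(h^{j+1})/(j+1)$, integrate by parts, and use
$\|\nabla\ell\|_\infty\lesssim\kappa$. In particular,
\begin{equation}\label{E:mt}
m_t=2p+s,\qquad\|s\|_{L^\infty_y}\lesssim\kappa^{1/2}.
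\end{equation}

\subsection*{The weight}
Fix $\ep>0$. At each time let $\Phi(y)=\frac\ep2y^2-\int_0^ym$, let $\Phi^{**}$
be its convex envelope, and put
$$
\Omega=\{\Phi>\Phi^{**}\},\qquad X=\ep y-(\Phi^{**})',\qquad\sigma=X' .
$$
Since $\Phi''=\ep-\rho$ and $\rho$ is integrable and tends to $0$, the open set
$\Omega$ is bounded, locally uniformly in time. For $f=f(y)$, let $\cA f$
equal $f$ off $\Omega$, and equal the mean of $f$ on each component of
$\Omega$.

\begin{lemma}[Properties of the weight]\label{L:weight}
We have $0\le X\le\|h\|_2^2$, and the following hold.
\begin{enumerate}
\item[(a)] $\sigma=\ep$ on $\Omega$, $\rho\le\ep$ off $\Omega$, and
$\sigma=\cA\rho$ almost everywhere.
\item[(b)] If an interval $Q$ is not contained in $\Omega$, then
$\int_Q\rho\le2\ep|Q|$.
\item[(c)] $X$ is locally Lipschitz in $(t,y)$, and $X_t=\cA m_t$ almost
everywhere.
\end{enumerate}
\end{lemma}

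\begin{proof}
The envelope is $C^1$ and is affine on each component of $\Omega$. At a point
$y\notin\Omega$ the graph of $\Phi$ lies above its tangent, so $X(y)=m(y)$ and
$\Phi''(y)\ge0$. This proves (a) and the bounds on $X$. At such a point
Taylor's formula gives $\int_0^{2r}(2r-z)\rho(y\pm z)\,dz\le2\ep r^2$. Hence
$\int_0^r\rho(y\pm z)\,dz\le2\ep r$, which is (b).

The formula
$$
(\Phi^{**})'(y)=\sup_{a<y}\,\inf_{b>y}\frac{\Phi(b)-\Phi(a)}{b-a}
$$
shows that $\|X(t)-X(t')\|_\infty\le\|m(t)-m(t')\|_\infty$. So $X$ is
Lipschitz, and for almost every $t$ the derivative $X_t$ exists for almost
every $y$. At such a time the function
$w=\Phi-\Phi^{**}=\int_{-\infty}^y(X-m)$ is differentiable in $t$ for every
$y$, and $w_t=\int_{-\infty}^y(X_t-m_t)$. Since $w\ge0$, we have $w_t=0$
wherever $w=0$. Thus $X_t=m_t$ almost everywhere off $\Omega$, and $X_t-m_t$
has integral zero on each component. On the open spacetime set $\{w>0\}$ we
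have $X_y=\ep$, so $X_t$ is constant on each component. This proves (c).
\end{proof}

\begin{lemma}[Coercivity]\label{L:coercive}
There are $c,C>0$ depending only on $A$ such that, for $\ep\le c$,
$$
\frac1\ep\Big(\int\sigma\big(g^2-\tfrac\mu3h^6\big)\,dx\,dy-\int p\,\cA p\,dy\Big)
\ge c\|h\|_6^6-C\ep .
$$
\end{lemma}

\begin{proof}
For each $y$ we have $\int h^6dx\le\rho^2\int h_x^2dx$. The set
$\{\rho\le2\ep\}$ therefore contributes $O(\ep^2)$ to $\int h^6$. Off $\Omega$
we also have $p^2\le\sigma\int g^2dx$, so it remains to consider $\Omega$.

For a component $Q$ put $\lambda=\int_Qp\big/\int_Q\rho$, and let $a_Q,b_Q,n_Q$
be the integrals of $h_x^2$, $(g-\lambda h)^2$, $h^6$ over $\R\times Q$.
Because $\int_Q\rho=\ep|Q|$, the contribution of $Q$ to the left side is
exactly $b_Q-\frac\mu3n_Q$. This settles the case $\mu=-1$, and also the
components on which $\rho\le2\ep$. There are $O(1/\ep)$ other components,
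since $\rho\le\ep$ at their endpoints and $\|\rho_y\|_1\lesssim1$.

Let $\mu=1$ and let $Q$ be one of them. Put $f(x,y)=h(x-\lambda y,y)$ for
$y\in Q$. On $\R\times Q$ the integrals of $f_x^2$, $(\pa_x^{-1}f_y)^2$, $f^6$
are $a_Q,b_Q,n_Q$. Extend $f$ beyond each endpoint $y_0$ of $Q$ by
$e^{|y-y_0|\pa_x^2}f(\cdot,y_0)$. The extension lies in $\E$. By Plancherel's
theorem, each half-plane adds $\rho(y_0)/2\le\ep/2$ to each of the first two
integrals. Hence \eqref{E:sharp} and \eqref{E:trap} give
$$
\tfrac13n_Q\le a_0^{-2}(a_Q+\ep)^2(b_Q+\ep)\le\gamma b_Q+C\ep(a_Q+\ep),
$$
with $\gamma=\gamma(A)\in[\frac12,1)$. Thus
$b_Q-\frac13n_Q\ge c\,n_Q-C\ep(a_Q+\ep)$, and we sum over $Q$.
\end{proof}

Now fix a large integer $n$. Let $X_j,\sigma_j,\Omega_j,\cA_j$ correspond to
$\ep_j=2^{-j}$, and define
$$
Y=\frac1n\sum_{j=n+1}^{2n}\frac{X_j}{\ep_j},\qquad
Z=\frac2n\sum_{j=n+1}^{2n}\frac{\cA_jp}{\ep_j}.
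$$
By Lemma \ref{L:weight} and \eqref{E:mt},
\begin{equation}\label{E:Y}
0\le Y'\le1,\qquad\|Y\|_\infty\le C_n,\qquad\|Y_t-Z\|_\infty\le C_n\kappa^{1/2}.
\end{equation}
On functions of $y$ alone, $P_M$ localizes to $|\eta|\sim M^2$. We write
$f_{\ll M}=P_{\le M/8}f$, so that a product such as $Y_Mf_{\ll M}$ has
frequency $\Lambda\sim M$. With $k_M(y)=M^2(1+M^2|y|)^{-2}$, Minkowski's
inequality gives
\begin{equation}\label{E:slice}
\|f_{\ll M}(\cdot,y)\|_{L^2_x}+\|P_{\le M}f(\cdot,y)\|_{L^2_x}
\lesssim\big(k_M*\|f\|_{L^2_x}\big)(y).
\end{equation}
The Carleson measure property of $\BMO$ functions and Carleson's embedding
theorem \cite[Chapters II and IV]{Stein} then give, for $b=b(y)$,
\begin{equation}\label{E:carleson}
\sum_M\big\|(|b_M|+M^{-2}|b_M'|)(|f_{\ll M}|+|P_{\le M}f|)\big\|_2^2
\lesssim\|b\|_{\BMO}^2\|f\|_2^2 .
\end{equation}

\begin{lemma}[Gain from averaging]\label{L:average}
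We have
$$
\|Y'\|_{\BMO}\lesssim n^{-1},\qquad
\Big\|\sum_MZ_Mh_{\ll M}\Big\|_2\lesssim n^{-1/2}.
$$
\end{lemma}

\begin{proof}
Given an interval $Q$, let $\beta$ be the supremum of the means of $\rho$ over
intervals containing $Q$. If $\ep_j<\beta/2$, then $Q\subset\Omega_j$ by
Lemma \ref{L:weight}(b), so $\sigma_j$ is constant on $Q$. If $\ep_j>2\beta$,
every component of $\Omega_j$ that meets $Q$ is shorter than $Q$, since
otherwise $\rho$ would have mean at least $\ep_j/2$ on their union. In that
case $\int_Q\sigma_j\le\int_{3Q}\rho\le3\beta|Q|$. The mean oscillations of
$\sigma_j/\ep_j$ on $Q$ therefore have bounded sum, which proves the first
claim.

Let $r_M=k_M*\rho$. By orthogonality and \eqref{E:slice}, the square of the
second quantity is $\lesssim\sum_M\int Z_M^2r_M\,dy$. Let $D_M$ be convolution
with $M^2\omega(M^2y)$, where
$\omega=\mathbf1_{(0,1/2)}-\mathbf1_{(-1/2,0)}$. Since $\widehat\omega\ne0$ for
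$\frac14\le|\eta|\le4$, the function $Z_M$ is the convolution of $D_MZ$ with a
Schwartz kernel at scale $M^{-2}$. As $k_M*r_M\lesssim r_M$, we obtain
$\int Z_M^2r_M\lesssim\int(D_MZ)^2r_M$.

If $D_M\cA_jp(y)\ne0$, then some point within $M^{-2}$ of $y$ lies outside
$\Omega_j$, and so $r_M(y)\lesssim\ep_j$ by Lemma \ref{L:weight}(b). The sum of
$r_M(y)/\ep_j$ over such $j$ is bounded. By the Cauchy--Schwarz inequality,
$$
(D_MZ)^2r_M\lesssim n^{-2}\sum_j\ep_j^{-1}(D_M\cA_jp)^2 .
$$
Finally, $\sum_M\|D_M\cA_jp\|_2^2\lesssim\|\cA_jp\|_2^2\le\ep_j\|g\|_2^2$, by
Plancherel's theorem and Lemma \ref{L:weight}(a). Summing over $j$ gives
$O(1/n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:virial}]
For a weight $b(y)$ define
$$
B(b)=\int b\,hg-\sum_M\int b_M\,h_{\ll M}\,g .
$$
By \eqref{E:carleson}, $|B(b)|\lesssim\|b\|_\infty$. Only $M\gtrsim1$ occur in
the sum, and $h$ is smooth. So $B(b)=\int b\pi\,dy$ with $\pi\in C^1_tL^1_y$,
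and $B(Y)$ is Lipschitz in time. Its derivative consists of three parts.

\emph{The motion of the weight.} By \eqref{E:Y} and Lemma \ref{L:average},
$$
B(Y_t)=\int Zp\,dy+O(n^{-1/2}+C_n\kappa^{1/2}).
$$

\emph{The linear flow.} We use \eqref{E:mom}, and expand $Y'=\sum_MY'_M$ in
$L^2$. This part equals
$$
-2\int Y'g^2+2\sum_M\int Y_M'\,g_{\ll M}\,g-\sum_M\int Y_M''\,(P_{>M/8}H)\,g .
$$
The correction in $B$ has removed the low frequencies of $H$ from the last
sum. The middle sum is $O(1/n)$ by \eqref{E:carleson} and Lemma
\ref{L:average}. In the last sum write $g=P_{\le M}g+\sum_{K>M}g_K$, and note
that
$$
\sum_MM^4\|\mathbf1_{\Lambda\ge M/64}H\|_2^2\lesssim\|\Lambda^2H\|_2^2\lesssim1 .
$$
The terms with $P_{\le M}g$ then total $O(1/n)$ by \eqref{E:carleson}. The
term with $g_K$ involves only frequencies $\Lambda\ge K/64$ of $H$, so it is
$\lesssim n^{-1}M^2\|\mathbf1_{\Lambda\ge K/64}H\|_2\|g_K\|_2$. Summed over
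$M<K$ and over $K$, this is again $O(1/n)$.

\emph{The nonlinearity.} After integration by parts this part equals
$$
\mu\int(h^5+e)(2Yh_y+Y'h-T),\qquad
T=\sum_M\big[(Y_Mh_y)_{\ll M}+\pa_y(Y_Mh_{\ll M})\big].
$$
With $\tilde h_N=\sum_{N/4\le K\le4N}h_K$ we can regroup $T=\sum_NT_N$, where
$$
T_N=(Y_N\pa_y\tilde h_N)_{\ll N}+(P_{>4N}Y)\,\pa_yh_N+(P_{>4N}Y')\,h_N .
$$
We have $\|Y_M\|_\infty\lesssim n^{-1}M^{-2}$. Using this for the first two
terms and \eqref{E:carleson} for the third, we get
$\|T_N\|_2\lesssim n^{-1}\|\tilde h_N\|_2$. Also
$\|T_N\|_\infty\lesssim N^{1/2}$. Hence $\|T\|_6\lesssim n^{-1/3}$ by
\eqref{E:sum}. In view of \eqref{E:e}, this part equals
$$
\frac{2\mu}3\int Y'h^6+O(n^{-1/3}+C_n\kappa^{1/2}).
$$

The three main terms add up to $-2$ times the mean over $j$ of the left side
in Lemma \ref{L:coercive}. Therefore
$$
c\|h\|_6^6\le-\frac d{dt}B(Y)+Cn^{-1/3}+C_n\kappa^{1/2},\qquad|B(Y)|\le C_n .
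$$
We integrate in time and rescale. For every $K$,
\begin{equation}\label{E:virialK}
\int_I\|P_{>K}u\|_6^6\,dt\lesssim n^{-1/3}|I|
+C_n\Big(K^{-3}+\int_I\kappa_K^{1/2}\,dt\Big),
\end{equation}
where $\kappa_K=K\|P_{>K}u\|_2+K^{-1/2}\|P_{\le K}u\|_\infty$. Bernstein's
inequality and Schur's test give $\sum_K\kappa_K(t)^2\lesssim1$. So there is
$K\in[R^{-1/6}N,N/2]$ with $\int_I\kappa_K^2\lesssim|I|/\log R$. For this $K$
we have $K^{-3}\le R^{-1/2}|I|$ and $\|P_{>N}u\|_6\lesssim\|P_{>K}u\|_6$. It
remains to take first $n$ and then $R$ large in \eqref{E:virialK}.
\end{proof}

\section{The spacetime bound}\label{S:spacetime}

\begin{theorem}[A priori bound]\label{T:S}
A smooth solution satisfying \eqref{E:trap} obeys $\|u\|_{S(I)}\le C(A)$ on
every interval $I$ of its lifespan.
\end{theorem}

Fix $\delta_0=\delta_0(A)$ so small that, when $\|u\|_{S(I)}=\delta_0$, the
left side of \eqref{E:duh} with $q=15$ is at most $\delta_0/8$. Divide time
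into consecutive intervals with $\|u\|_{S(I)}=\delta_0$, which we call
\emph{steps}. We have to bound their number.

For $G\ge1$ and a step $I$, let $N_I$ be the dyadic number with
$G\le N_I^3|I|<8G$. We call $I$ \emph{$G$-regular} if
$\|P_{\le N_I}u\|_{S(I)}\ge\delta_0/8$. Regular steps cannot form long runs,
and every other step yields a linear wave that persists.

\begin{lemma}[Runs of regular steps]\label{L:runs}
At most $r(G)=r(G,A)$ consecutive steps can be $G$-regular.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $G$. Let $I$ be $G$-regular. Bernstein's
inequality gives $\|P_{\le K}u\|_{S(I)}\lesssim(K^3|I|)^{1/15}$. So there is
$K_I\sim|I|^{-1/3}$ such that $u^I=(P_{\le N_I}-P_{\le K_I})u$ satisfies
$\|u^I\|_{S(I)}\ge\delta_0/16$. We have
$$
\|u^I\|_{10}\lesssim N_I^{1/5}\|u^I\|_6\lesssim N_I^{1/5},\qquad
\|u^I\|_{10}^{10}\lesssim N_I^{-2}\|u^I\|_\infty^8 .
$$
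It follows that
\begin{equation}\label{E:regular}
\int_I\|u^I\|_6^6\,dt\gtrsim|I|,\qquad|u_N(t,z)|\gtrsim N^{1/2}
\end{equation}
for some $N\sim|I|^{-1/3}$, $t\in I$ and $z\in\R^2$.

\emph{Step 1.} There is $\theta>0$ such that every union $J$ of consecutive
regular steps contains a step of length at least $\theta|J|$. Indeed, let
$\delta$ be small compared with the constant in \eqref{E:regular}, take $R$
from Proposition \ref{P:virial}, and choose $M$ with $R\le M^3|J|<8R$. If all
steps in $J$ were shorter than $\theta|J|$, with $\theta$ small, then
$K_I\ge2M$ and $\|u^I\|_6\lesssim\|P_{>M}u\|_6$ for each of them. Summing
\eqref{E:regular} would give $|J|\lesssim\delta|J|$, which is false.

\emph{Step 2.} Let $J_1$ be a run of regular steps, and pick a step
$I_1\subset J_1$ with $|I_1|\ge\theta|J_1|$. Remove the steps longer than
$\theta|J_1|/2$, of which there are at most $2/\theta$. Let $J_2$ be the
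remaining run with the most steps, and repeat. Given $k$, if $J_1$ has enough
steps we obtain $I_1,\dots,I_k$ and a time $t_*\in J_k$ such that
$$
|I_{i+1}|\le\tfrac12|I_i|,\qquad|t-t_*|\le\theta^{-1}|I_i|\quad\text{for }t\in I_i .
$$

\emph{Step 3.} Fix $i$ and take $N,t,z$ from \eqref{E:regular} for $I_i$.
Rescale and translate so that $N=1$ and $z=0$; then $|t-t_*|\lesssim1$. Let
$\psi=\chi(|x|/D)\chi(|y|/D^2)$. Since the kernel of $P_1$ is Schwartz and
$\|u\|_6\lesssim1$, we have $\int\psi u(t)^2\ge c$ for all large $D$. On the
support of $\psi$ the integral of $u^2$ is $O(D^2)$, so the right side of
\eqref{E:mass} is $O(1/D)$. For a fixed large $D$ we conclude that
$\int\psi u(t_*)^2\ge c/2$. On the other hand,
$$
\int\psi(P_{\le\nu}u)^2\lesssim D^3\nu,\qquad\|P_{>1/\nu}u\|_2\lesssim\nu .
$$
Fix a small dyadic $\nu$ and undo the scaling. Then $\Lambda u(t_*)$ has $L^2$
norm $\gtrsim1$ on the band $\nu N\le\Lambda\le2N/\nu$. As $i$ varies these
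bands have bounded overlap, so $k\lesssim1$.
\end{proof}

For a frequency $N$ and a point $(\tau,z)$ define
$$
\phi_{N,\tau,z}=N^{-1/2}\Lambda^{-1}e^{-\tau L}P_N\delta_z,
$$
where $\delta_z$ is the Dirac mass at $z$. These functions all have the same
$L^2$ norm. Two of them are orthogonal unless $N\sim N'$, and \eqref{E:disp}
gives
\begin{equation}\label{E:gram}
|\langle\phi_{N,\tau,z},\phi_{N',\tau',z'}\rangle|\lesssim(N^3|\tau-\tau'|)^{-1}.
\end{equation}

\begin{lemma}[Persistent radiation]\label{L:radiation}
There is $c_0=c_0(A)>0$ such that for every integer $q\ge1$ and every
sufficiently large $G$, depending on $q$ and $A$, the following holds. Let $I$
be a step that is not $G$-regular and has at least $q$ steps on each side.
Then there are a union $J$ of $q$ consecutive steps adjacent to $I$, and
parameters $N$, $\tau\in I$, $z$, such that
$$
N^3\operatorname{dist}(\tau,J)\ge G/2,\qquad
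|\langle\Lambda e^{-tL}u(t),\phi_{N,\tau,z}\rangle|\ge c_0\quad\text{for all }t\in J .
$$
\end{lemma}

\begin{proof}
Cut $I$ at its midpoint. On one half $I'$ we have
$\|u\|_{S(I')}\ge\delta_0/2$. Let $t_0$ be the endpoint of $I$ not in $I'$, and
let $J$ consist of the $q$ steps on the other side of $t_0$. Since $I$ is not
regular, the choice of $\delta_0$ gives
$$
\|P_{>N_I}e^{(t-t_0)L}u(t_0)\|_{S(I')}\ge\tfrac38\delta_0-C\delta_0^4\gtrsim1 ,
$$
where we decrease $\delta_0$ once more if necessary. By \eqref{E:refstr} there
are $N>N_I$, $\tau\in I'$ and $z$ such that
$$
\lambda(t)=\langle\Lambda e^{-tL}u(t),\phi_{N,\tau,z}\rangle
=N^{-1/2}\big(P_Ne^{(\tau-t)L}u(t)\big)(z)
$$
satisfies $|\lambda(t_0)|\ge2c_0$. Here $c_0$ depends only on $A$, and
$\operatorname{dist}(\tau,J)\ge|I|/2$. By Bernstein's inequality and
\eqref{E:disp},
$$
|\lambda'(t)|\lesssim N^{-1/5}|t-\tau|^{-4/5}\|u(t)\|_{10}^4 .
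$$
H\"older's inequality now gives
$$
\int_J|\lambda'|\lesssim(N^3|I|)^{-1/15}\|u\|_{S(J)}^4\lesssim G^{-1/15}q^{4/15},
$$
which is at most $c_0$ when $G$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:S}]
Fix an integer $k$ and set $q_k=1$. For $j=k,\dots,1$ choose $G_j\ge k$ so that
Lemma \ref{L:radiation} applies with $q=q_j$, and put
$q_{j-1}=2q_j+r(G_j)+1$.

Suppose that there is a union $J_0$ of $q_0$ consecutive steps. Given a union
$J_{j-1}$ of $q_{j-1}$ consecutive steps, one of its middle $r(G_j)+1$ steps is
not $G_j$-regular, by Lemma \ref{L:runs}. Lemma \ref{L:radiation} then produces
a union $J_j\subset J_{j-1}$ of $q_j$ steps and a function
$\phi_j=\phi_{N_j,\tau_j,z_j}$ with $\tau_j\in J_{j-1}$.

For $i<j$ we have $\tau_j\in J_i$, so $|\langle\phi_i,\phi_j\rangle|\lesssim1/k$
by \eqref{E:gram}. The Gram matrix of $\phi_1,\dots,\phi_k$ is thus bounded
independently of $k$. Any $t\in J_k$ lies in all the $J_j$, and Bessel's
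inequality gives
$$
kc_0^2\le\sum_{j=1}^k|\langle\Lambda e^{-tL}u(t),\phi_j\rangle|^2
\lesssim\|\Lambda u(t)\|_2^2\lesssim1 .
$$
This is impossible for $k=k(A)$ large. Hence there are fewer than $q_0$ steps,
and $q_0$ depends only on $A$.
\end{proof}

\section{Regularity and perturbation theory}\label{S:regularity}

For a continuous path $f:I\to L^2$, let $\|f\|_{V^2}$ be the sum of
$\sup_t\|f(t)\|_2$ and the supremum of
$(\sum_j\|f(t_{j+1})-f(t_j)\|_2^2)^{1/2}$ over partitions of $I$.

\begin{lemma}[Maximal function estimates]\label{L:max}
If $w$ has frequency $N/2\le\Lambda\le2N$, then
$$
N^{-13/14}\|w\|_{L^{7/2}_yL^\infty_{t,x}}+N^{-17/14}\|w\|_{L^{7/2}_xL^\infty_{t,y}}
\lesssim\|e^{-tL}w\|_{V^2}.
$$
\end{lemma}

\begin{proof}
We may take $N=1$. By the embedding $V^2\subset U^{7/2}$ \cite[\S2]{HHK}, $w$ is
an absolutely convergent combination of functions
$\sum_j\mathbf1_{I_j}e^{tL}f_j$ with disjoint $I_j$ and
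$\sum_j\|f_j\|_2^{7/2}\le1$. So it suffices to treat free waves. Let $\Psi$ be
the kernel of $e^{tL}$, smoothly cut off to $\Lambda\sim1$. By the $TT^*$
argument it is enough to show that $\sup_{t,x}|\Psi|\in L^{7/4}_y$ and
$\sup_{t,y}|\Psi|\in L^{7/4}_x$.

Write $\Psi=\sum_\nu\Psi_\nu$, where $|\xi|\sim\nu\lesssim1$ in $\Psi_\nu$.
Stationary phase in $\eta$ and \eqref{E:disp} give
$$
|\Psi_\nu|\lesssim\min(\nu,\ \nu^{3/2}|t|^{-1/2},\ |t|^{-1}).
$$
Let $|y|\ge1$. If $|t|\ll\nu|y|$, integration by parts in $\eta$ gives
$|\Psi_\nu|\lesssim\nu/|y|$. Otherwise
$|\Psi_\nu|\lesssim\min(\nu|y|^{-1/2},(\nu|y|)^{-1})$. Summing in $\nu$ gives
$|\Psi|\lesssim|y|^{-3/4}$.

Let $|x|\ge1$. If $|t|\ll\nu^2|x|$, integration by parts in $\xi$ gives
$|\Psi_\nu|\lesssim\min(\nu,1/|x|)$. Otherwise
$|\Psi_\nu|\lesssim\min(\nu^{1/2}|x|^{-1/2},(\nu^2|x|)^{-1})$. Summing gives
$|\Psi|\lesssim|x|^{-3/5}$. Both exponents exceed $4/7$, and $\Psi$ is bounded.
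\end{proof}

For functions on $I\times\R^2$, $I=[t_0,t_1]$, define
\begin{gather*}
[V]_N=\|V\|_{L^1_yL^\infty_{t,x}}+N^{-1}\|V\|_{L^1_xL^\infty_{t,y}},\\
\|w\|_{\mathcal Z_N}^2=\|w\|_{L^\infty L^2}^2+N\sup_{[V]_N\le1}\iint|V|w^2 .
\end{gather*}
Both norms are translation invariant, so convolution with an integrable kernel
is bounded in them. The next estimate allows a large potential, and this is
why we prove it by positive commutators.

\begin{lemma}[Local smoothing]\label{L:smooth}
Let $w\in C^1(I;H^\infty)$ be real, with spectrum in $N/2\le\Lambda\le2N$ and
in one of the regions $|\eta|\ge\xi^2$ or $|\eta|\le\frac32\xi^2$. Suppose that
$(\pa_t-L)w+Vw_x=F$, where $V$ is real and $\|V\|_\infty\le cN^2$ for a small
absolute constant $c$. Then
\begin{equation}\label{E:smooth}
\|w\|_{\mathcal Z_N}^2\lesssim\|w(t_0)\|_2^2
+\iint|F|w^\sharp+\iint\big(|V_x|+N^{-1}|V_y|\big)(w^\sharp)^2,
\end{equation}
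where $w^\sharp=\sum_{a\le2,\,b\le1}N^{-a-2b}|\pa_x^a\pa_y^bw|$.
\end{lemma}

\begin{proof}
Call the right side $\mathcal R$. The $L^2$ identity gives
$\|w\|_{L^\infty L^2}^2\lesssim\mathcal R$. Let $c_1>0$ be a small constant.

In the first region take $\varphi=\arctan(c_1N^2(y-y_0))$. By \eqref{E:mom},
$$
\frac d{dt}\int\varphi w_xw_y=-2\int\varphi'w_y^2+\frac12\int\varphi'''w^2
-\int\varphi V_yw_x^2-\int F(2\varphi w_{xy}+\varphi'w_x).
$$
Here $|\eta|\sim N^2$, so $N^2w$ is the convolution of $w_y$ with a Schwartz
kernel at scale $N^{-2}$, and $N^4\int\varphi'w^2\lesssim\int\varphi'w_y^2$.
Since $|\varphi'''|\lesssim c_1^2N^4\varphi'$, we obtain
$\iint\varphi'w_y^2\lesssim N^3\mathcal R$. Sobolev's inequality in $y$ gives
$\iint w(t,x,y_0)^2\,dx\,dt\lesssim N^{-1}\mathcal R$ for all $y_0$, which
implies \eqref{E:smooth}.

In the second region take $\varphi=\arctan(c_1N(x-x_0))$. As in \eqref{E:mass},
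$$
\frac d{dt}\int\varphi w_x^2=\int\varphi'(w_y^2-3w_{xx}^2)
+\int(\varphi'''+\varphi'V-\varphi V_x)w_x^2-2\int F(\varphi w_x)_x .
$$
We can write $w_y=\Pi w_{xx}$, where $\Pi$ is a smooth multiplier at frequency
$N$ with symbol bounded by $8/5$. The function $\zeta=\sqrt{\varphi'}$ satisfies
$|\zeta(x)-\zeta(x')|\le c_1N|x-x'|\zeta(x')$. Hence
$\|\zeta w_y\|_2\le(\frac85+Cc_1)\|\zeta w_{xx}\|_2$, and $(8/5)^2<3$. Since
$|\xi|\sim N$, the terms with $\varphi'''$ and $\varphi'V$ are absorbed as
before, and $\iint\varphi'w_{xx}^2\lesssim N^2\mathcal R$. This gives
$\iint w(t,x_0,y)^2\,dy\,dt\lesssim N^{-2}\mathcal R$ for all $x_0$, which again
implies \eqref{E:smooth}.
\end{proof}

Write $P_N=Q_N^1+Q_N^2$ with smooth multipliers supported in the two regions.
Lemma \ref{L:smooth} shows in particular that
$\|e^{tL}f_N\|_{\mathcal Z_N}\lesssim\|f\|_2$. For $M\ge N/32$ we have
$[V]_N\lesssim(M/N)[V]_M$, and the Cauchy--Schwarz inequality gives
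\begin{align}
N\iint|Vww'|&\lesssim[V]_M\|w\|_{\mathcal Z_N}\|w'\|_{\mathcal Z_M},\label{E:tri}\\
N\Big\|\int_{t_0}^te^{-sL}P_N(Vw')\,ds\Big\|_{V^2}&\lesssim[V]_M\|w'\|_{\mathcal Z_M}.
\label{E:triV}
\end{align}
For \eqref{E:triV}, pair the increment over each interval of a partition with
a function $f_j$, and apply the Cauchy--Schwarz inequality first on that
interval and then in $j$.

\begin{proposition}[Persistence and stability]\label{P:pert}
Let $s\ge1$. There is $\delta_1=\delta_1(A,s)>0$ such that the following holds.
Let $u,\tilde u$ be solutions whose $S(I)$ norms are at most $\delta_1$. Put
$\cN(t)=\int_{t_0}^te^{-t'L}u^5\,dt'$, and define $\tilde\cN$ likewise. Then on
$I$,
$$
\|\Lambda^{s+1}\cN\|_2\lesssim_s\|\Lambda^su(t_0)\|_2,\qquad
\|\Lambda^{7/4}(\cN-\tilde\cN)\|_2\lesssim\|\Lambda^{3/4}(u-\tilde u)(t_0)\|_2 .
$$
\end{proposition}

\begin{proof}
We treat two cases together. In case (i), $\tilde u=0$. In case (ii),
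$\tilde u$ is general, and we may use the conclusions of case (i) for $u$ and
for $\tilde u$. Put $d=u-\tilde u$ and
\begin{gather*}
z_N=\|d_N\|_{\mathcal Z_N},\qquad
x_N=\|d_N(t_0)\|_2+N\|P_N(\cN-\tilde\cN)\|_{V^2},\\
u^*_M=\sum_{K\le M}(|u_K|+|\tilde u_K|).
\end{gather*}
Thus $\|e^{-tL}d_N\|_{V^2}\lesssim x_N$. By smoothness, $z_N$ and $x_N$ are
bounded and decay rapidly as $N\to\infty$. Let $R$ be a large dyadic number,
and define $N_0$ by $R^{-6}\le N_0^3|I|<8R^{-6}$. The implicit constants below
do not depend on $R$ or $\delta_1$.

\emph{Step 1: bounds on the coefficients.}
Let $K\ge N_0$ and $\beta=K^{-1/2}\|u_K\|_{L^\infty(I\times\R^2)}$. The equation
gives $\|\pa_tu_K\|_\infty\lesssim K^{7/2}$. So $\|u\|_{10}\gtrsim\beta K^{1/5}$
on a subinterval of $I$ of length $\gtrsim\beta R^{-6}K^{-3}$, and hence
\begin{equation}\label{E:beta}
\beta^{16}\lesssim R^6\delta_1^{15}.
\end{equation}

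In case (i) we argue by continuity. Keeping $N_0$ fixed, we take all norms over
a subinterval $[t_0,t']$ on which $\|Nx_N\|_{\ell^2}\le C_1$, with $C_1$ to be
chosen. Since $\|P_N(u^5)\|_2\lesssim N$, we have
$Nx_N\lesssim N\|u_N(t_0)\|_2+N^3|I|$. So the frequencies $N\le N_0$ contribute
$O(1)$ to $\|Nx_N\|_{\ell^2}$, independently of $C_1$. Now combine Lemma
\ref{L:max} with the $L^\infty$ bounds on $u_K$. For the $y$ norm we use
\eqref{E:sum} with $(p,r)=(4,\frac72)$, and for the $x$ norm H\"older's
inequality. If $\delta_1$ is small in terms of $R$ and $C_1$, then by
\eqref{E:beta}
\begin{equation}\label{E:coef}
[(u_M^*)^4]_M\lesssim1\quad\text{for all }M,\qquad
[(u_M^*-u_{N_0}^*)^4]_M\lesssim R^{-4}\quad\text{for }M\ge N_0,
\end{equation}
and
\begin{equation}\label{E:coefsup}
\|u^*_M\|_\infty\lesssim(M/R)^{1/2}\quad\text{for }M\ge RN_0/32 .
\end{equation}
In case (ii) these bounds hold on all of $I$, and
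$\|u_M\|_{\mathcal Z_M}+\|\tilde u_M\|_{\mathcal Z_M}\lesssim M^{-1}$.

\emph{Step 2: the nonlinearity.}
Grouping terms by their highest frequency, we write
$$
u^5-\tilde u^5=\sum_M\big(\Gamma_Md_M+\Theta_Mu_M+\tilde\Theta_M\tilde u_M\big).
$$
Only $M\ge N/32$ contribute at frequency $N$. In case (i),
$\Gamma_M=\sum_{i=0}^4(P_{\le M}u)^i(P_{\le M/2}u)^{4-i}$ and
$\Theta_M=\tilde\Theta_M=0$. In case (ii),
$$
\Gamma_M=\sum_{i=0}^4(P_{\le M}u)^i(P_{\le M}\tilde u)^{4-i},\qquad
|\Theta_M|+|\tilde\Theta_M|\lesssim(u_M^*)^3\sum_{K<M}|d_K| .
$$
Put $y_M=0$ in case (i), and $y_M=\sum_{K<M}(K/M)^{13/14}x_K$ in case (ii). Let
$$
\Sigma_N=\sum_{M\ge N/32}(M/N)^{1/2}z_M,\qquad
\Sigma_N'=\sum_{M\ge N/32}(M/N)^{1/2}y_M .
$$
We claim that
\begin{equation}\label{E:system}
\begin{aligned}
z_N&\lesssim\|d_N(t_0)\|_2+R^{-1/14}(\Sigma_N+\Sigma_N'),\\
x_N&\lesssim\|d_N(t_0)\|_2+\Sigma_N+R^{-1/14}\Sigma_N' .
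\end{aligned}
\end{equation}

\emph{Step 3: $N\le RN_0$.}
We have $\|u_M^*\|_8\lesssim M^{1/8}$ and $\|d_K\|_8\lesssim K^{9/8}x_K$. So the
$M$th term above is $O(M^{1/2}(z_M+y_M))$ in $L^\infty_tL^1$. By Bernstein's
inequality,
$$
N\|P_N(u^5-\tilde u^5)\|_{L^1L^2}\lesssim N^3|I|(\Sigma_N+\Sigma_N')
\lesssim R^{-3}(\Sigma_N+\Sigma_N').
$$
Duhamel's formula and Minkowski's inequality give \eqref{E:system}.

\emph{Step 4: $N>RN_0$.}
By \eqref{E:coef}, $[\Gamma_M]_M\lesssim1$. To estimate $\Theta_M$, place $d_K$
in the norms of Lemma \ref{L:max}, the factor $(u^*_M)^{20/7}$ in those of
\eqref{E:coef}, and $(u^*_M)^{1/7}$ in $L^\infty$. With \eqref{E:coefsup} this
gives
\begin{equation}\label{E:Theta}
[\Theta_M]_M\|u_M\|_{\mathcal Z_M}
\lesssim M^{-1}(M/R)^{1/14}\sum_{K<M}K^{13/14}x_K=R^{-1/14}y_M,
\end{equation}
and the same holds for $\tilde\Theta_M$. The bound for $x_N$ now follows from
\eqref{E:triV}.

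To bound $z_N$, let $V$ be obtained from $\mu\Gamma_M$ by replacing every
projection by $P_{\le N/R}$. It has frequency $\Lambda\le8N/R$, and
\begin{gather*}
\|V\|_\infty\lesssim(N/R)^2,\qquad[V_x]_N\lesssim N/R,\qquad[V_y]_N\lesssim(N/R)^2,\\
[\mu\Gamma_M-V]_M\lesssim R^{-1}\quad\text{for }M\ge N/32 .
\end{gather*}
The last bound follows from \eqref{E:coef}, because $N/R>N_0$. Let $Q$ be
$Q_N^1$ or $Q_N^2$, and put $w=Qd$ and $d'=\sum_{N/4\le M\le4N}d_M$. Then
$(\pa_t-L)w+Vw_x=F$, where
$$
-F=[Q\pa_x,V]d'+Q\pa_x\sum_{M\ge N/32}
\big((\mu\Gamma_M-V)d_M+\mu\Theta_Mu_M+\mu\tilde\Theta_M\tilde u_M\big).
$$
In the commutator the kernel of $Q\pa_x$ is multiplied by a difference of two
values of $V$, and
$$
[V(\cdot-x',\cdot-y')-V]_N\lesssim R^{-1}(N|x'|+N^2|y'|).
$$
Also $\|w^\sharp\|_{\mathcal Z_N}\lesssim z_N$. So by \eqref{E:tri} and
\eqref{E:Theta}, the two integrals in \eqref{E:smooth} are
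$O(R^{-1/14}z_N(\Sigma_N+\Sigma_N'))$. This completes the proof of
\eqref{E:system}.

\emph{Step 5: summation.}
With respect to the norm $\|N^sz_N\|_{\ell^2}$, the map $z\mapsto\Sigma$ is
bounded for $s>\frac12$, and $x\mapsto\Sigma'$ is bounded for
$\frac12<s<\frac{13}{14}$. Take $s\ge1$ in case (i) and $s=\frac34$ in case
(ii). For $R$ large, \eqref{E:system} gives
$$
\|N^s(z_N+x_N)\|_{\ell^2}\lesssim_s\|\Lambda^sd(t_0)\|_2 .
$$
The constant does not depend on $C_1$. So in case (i) the bound with $s=1$
closes the continuity argument once $C_1=C_1(A)$ is large. The proposition
follows from the definition of $x_N$.
\end{proof}

\section{Extension to the energy space}\label{S:extension}

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{I:global}]
The data satisfying the hypotheses form an open subset of $\E$. Let
$\mathcal B$ be a small open ball about $u_0$ in this set. Then \eqref{E:trap}
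holds with one constant $A$ for all data $\phi\in\mathcal B\cap\cD$. For such
$\phi$, the smooth solution is
\begin{equation}\label{E:rep}
u(t)=e^{tL}\big(\phi-\mu\pa_x\cN[\phi](t)\big),\qquad
\cN[\phi](t)=\int_0^te^{-t'L}u^5\,dt' .
\end{equation}
By Theorem \ref{T:S}, its lifespan splits into a bounded number of intervals
on which the $S$ norm is as small as we wish. We iterate Proposition
\ref{P:pert}, using reflection for negative times. Together with conservation
of mass, this bounds all Sobolev norms of $u$ uniformly in time. So $u$ is
global. Iterating \eqref{E:duh} with $q=5$ gives $\|u^5\|_{L^1(\R;L^2)}\lesssim1$.
Consequently, uniformly in $t$ and in $\phi,\tilde\phi\in\mathcal B\cap\cD$,
\begin{equation}\label{E:final}
\begin{gathered}
\|\cN[\phi]\|_2\lesssim1,\qquad\|\Lambda^3\cN[\phi]\|_2\lesssim\|\Lambda^2\phi\|_2,\\
\|\Lambda^{7/4}(\cN[\phi]-\cN[\tilde\phi])\|_2\lesssim\|\Lambda^{3/4}(\phi-\tilde\phi)\|_2 .
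\end{gathered}
\end{equation}

Let $\mathcal C=C([-\infty,\infty];L^2)$. For smooth data $\cN[\phi]$ lies in
$\mathcal C$, and by interpolation so does $\Lambda^{7/4}\cN[\phi]$. The last
bound in \eqref{E:final} extends $\Lambda^{7/4}\cN$ to a continuous map
$\mathcal B\to\mathcal C$, and all three bounds persist. By interpolation,
$\Lambda\cN:\mathcal B\to\mathcal C$ is continuous too.

Let $\mathcal B'$ be the concentric ball of half the radius. For all large $N$
we have $P_{\le N}\mathcal B'\subset\mathcal B$. Following Bona--Smith
\cite{BS}, we compare $\phi\in\mathcal B'$ with $P_{\le N}\phi$ in
\eqref{E:final} and obtain
$$
N^2\|P_N\cN[\phi]\|_{\mathcal C}\lesssim c_N(\phi):=
N^{1/4}\|\Lambda^{3/4}P_{>N}\phi\|_2+N^{-1}\|\Lambda^2P_{\le N}\phi\|_2 .
$$
The $c_N$ are seminorms with $\|c_N(\phi)\|_{\ell^2}\lesssim\|\Lambda\phi\|_2$.
Their $\ell^2$ tails are therefore uniformly small along any convergent
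sequence in $\E$. It follows that $\Lambda^2\cN:\mathcal B'\to\mathcal C$ is
continuous.

Since $\|\pa_xf\|_{\E}\le\|\Lambda f\|_2+\|\Lambda^2f\|_2$, formula
\eqref{E:rep} now shows that $\phi\mapsto e^{-tL}u(t)$ extends continuously
from $\mathcal B'$ to $C([-\infty,\infty];\E)$. The function $u$ so obtained is
a limit of smooth solutions in $L^\infty(\R;\E)$, and hence in
$L^\infty(\R;L^6)$. It solves \eqref{E:KP}, conserves mass and energy, and
inherits the bound of Theorem \ref{T:S} by Fatou's lemma. The values of
$e^{-tL}u(t)$ at $t=\pm\infty$ are the scattering states $\phi_\pm$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} J. L. Bona and R. Smith,
\emph{The initial-value problem for the Korteweg--de Vries equation},
Philos. Trans. Roy. Soc. London Ser. A 278 (1975), 555--601.

\bibitem{dBS} A. de Bouard and J.-C. Saut,
\emph{Solitary waves of generalized Kadomtsev--Petviashvili equations},
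Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 211--236.

\bibitem{B} J. Bourgain,
\emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger
equation in the radial case}, J. Amer. Math. Soc. 12 (1999), 145--171.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem{GM} Z. Guo and L. Molinet,
\emph{On the well-posedness of the KP-I equation}, arXiv:2404.12364.

\bibitem{GS} B. Gustafsson and M. Sakai,
\emph{Properties of some balayage operators, with applications to quadrature
domains and moving boundary problems}, Nonlinear Anal. 22 (1994), 1221--1245.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch,
\emph{Well-posedness and scattering for the KP-II equation in a critical space},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

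\bibitem{HNS} N. Hayashi, P. I. Naumkin and J.-C. Saut,
\emph{Asymptotics for large time of global solutions to the generalized
Kadomtsev--Petviashvili equation}, Comm. Math. Phys. 201 (1999), 577--590.

\bibitem{HR} J. Holmer and S. Roudenko,
\emph{A sharp condition for scattering of the radial 3D cubic nonlinear
Schr\"odinger equation}, Comm. Math. Phys. 282 (2008), 435--467.

\bibitem{IKT} A. D. Ionescu, C. E. Kenig and D. Tataru,
\emph{Global well-posedness of the KP-I initial-value problem in the energy
space}, Invent. Math. 173 (2008), 265--304.

\bibitem{IN} R. J. I\'orio and W. V. L. Nunes,
\emph{On equations of KP-type},
Proc. Roy. Soc. Edinburgh Sect. A 128 (1998), 725--743.

\bibitem{KP} B. B. Kadomtsev and V. I. Petviashvili,
\emph{On the stability of solitary waves in weakly dispersing media},
Sov. Phys. Dokl. 15 (1970), 539--541.

\bibitem{KM} C. E. Kenig and F. Merle,
\emph{Global well-posedness, scattering and blow-up for the energy-critical,
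focusing, non-linear Schr\"odinger equation in the radial case},
Invent. Math. 166 (2006), 645--675.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega,
\emph{Well-posedness and scattering results for the generalized
Korteweg--de Vries equation via the contraction principle},
Comm. Pure Appl. Math. 46 (1993), 527--620.

\bibitem{KZ} C. E. Kenig and S. N. Ziesler,
\emph{Local well posedness for modified Kadomstev--Petviashvili equations},
Differential Integral Equations 18 (2005), 1111--1146.

\bibitem{KS} C. Klein and J.-C. Saut,
\emph{Numerical study of blow up and stability of solutions of generalized
Kadomtsev--Petviashvili equations}, J. Nonlinear Sci. 22 (2012), 763--811.

\bibitem{Liu} Y. Liu,
\emph{Blow up and instability of solitary-wave solutions to a generalized
Kadomtsev--Petviashvili equation}, Trans. Amer. Math. Soc. 353 (2001), 191--208.

\bibitem{Luo} Y. Luo,
\emph{Normalized ground states and threshold scattering for focusing NLS on
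$\R^d\times\mathbb T$ via semivirial-free geometry}, arXiv preprint, 2022.

\bibitem{MST} L. Molinet, J.-C. Saut and N. Tzvetkov,
\emph{Global well-posedness for the KP-I equation},
Math. Ann. 324 (2002), 255--275; correction, ibid. 328 (2004), 707--710.

\bibitem{PV} F. Planchon and L. Vega,
\emph{Bilinear virial identities and applications},
Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

\bibitem{Saut} J.-C. Saut,
\emph{Remarks on the generalized Kadomtsev--Petviashvili equations},
Indiana Univ. Math. J. 42 (1993), 1011--1026.

\bibitem{Stein} E. M. Stein,
\emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory
integrals}, Princeton University Press, 1993.

\bibitem{SZ} Q. Su and Z. Zhao,
\emph{Scattering below the ground state for the three-dimensional focusing
energy-critical NLS}, arXiv:2609.30228.

\bibitem{Tao} T. Tao,
\emph{Global well-posedness and scattering for the higher-dimensional
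energy-critical nonlinear Schr\"odinger equation for radial data},
New York J. Math. 11 (2005), 57--80.

\bibitem{TF} S. K. Turitsyn and G. E. Fal'kovich,
\emph{Stability of magnetoelastic solitons and self-focusing of sound in
antiferromagnets}, Sov. Phys. JETP 62 (1985), 146--152.

\end{thebibliography}
\end{document}
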